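\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\emb}{\preceq}

\begin{document}

\title[A dimension-free embedding theorem]{Symplectic eigenvalues and a
dimension-free embedding theorem for convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53D05, 53D35, 52A23, 15A18}
\keywords{Williamson's theorem, symplectic eigenvalue, symplectic embedding,
convex body, symplectic capacity, covering number}

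\begin{abstract}
The smallest ball into which a linear symplectic map can send an ellipsoid is
determined by the least symplectic eigenvalue of its matrix. For nonlinear maps we
show that the geometric mean of the symplectic eigenvalues takes over this role, up
to a factor of $4$. We then prove a corresponding theorem for all convex bodies:
every convex body in $\R^{2n}$ is carried by a Hamiltonian diffeomorphism into a
ball whose radius is at most an absolute constant times that of the ball of equal
volume. As an application, Viterbo's volume-capacity inequality holds up to an
absolute constant for every generalised symplectic capacity.
\end{abstract}

\maketitle

\section{Introduction}

Write the points of $\R^{2n}$ as $x=(q,p)$, and put
$$J=\begin{bmatrix}O&I_n\\-I_n&O\end{bmatrix}.$$
A matrix $M$ is \emph{symplectic} when $M^TJM=J$, and a smooth map is symplectic
when all its Jacobian matrices are. Equivalently, it preserves the form
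$\sum dq_j\wedge dp_j$. Williamson's theorem \cite{wil} attaches to a real positive
definite matrix $A$ of order $2n$ its \emph{symplectic eigenvalues}
$d_1(A)\le\cdots\le d_n(A)$. In geometric terms, a symplectic matrix carries the
ellipsoid $E_A=\{x:\langle x,Ax\rangle\le1\}$ onto
\begin{equation}\label{eq:ell}
E(a)=E(a_1,\dots,a_n)=\Big\{(q,p):\sum_{j=1}^n\frac{\pi(q_j^2+p_j^2)}{a_j}\le1\Big\},
\qquad a_j=\frac{\pi}{d_j(A)}.
\end{equation}
We denote the ball $E(b,\dots,b)$ by $B(b)$ or $B^{2n}(b)$.

The linear theory of these numbers is well developed. Bhatia and Jain \cite{bj}
established its basic inequalities, Jain and Mishra \cite{jm} proved an analogue of
Lidskii's theorem, and Paradan \cite{par} found all the inequalities for a sum of two
matrices. A special case of these results is that $d_j$ is monotone. It follows that
$E_A$ has a linear symplectic image in $B(b)$ exactly when $b\ge\pi/d_1(A)$.

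This paper concerns the nonlinear form of the same question. Given a convex body
$K\subset\R^{2n}$, how small a ball contains a symplectic image of $K$? Symplectic
maps preserve volume, so $B(b)$ can contain such an image only if
\begin{equation}\label{eq:V}
b\ge V(K):=(n!\,\vol K)^{1/n}.
\end{equation}
For an ellipsoid, $V(E_A)=\pi/(d_1(A)\cdots d_n(A))^{1/n}$.

Since Gromov's non-squeezing theorem \cite{gro} it has been known that symplectic
embeddings obey constraints other than volume. In 2000 Viterbo \cite{vit} conjectured
that every normalised symplectic capacity of a convex body is at most $V(K)$. This
amounts to embedding $K$ in the cylinder $B^2(b)\times\R^{2n-2}$ for every $b>V(K)$.
He proved it up to a factor of order $n$. In 2008 Artstein-Avidan, Milman and Ostrover
\cite{amo} reduced the factor to an absolute constant, using linear maps. In 2024
Haim-Kislev and Ostrover \cite{ho} showed that the constant cannot be $1$. Convexity
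matters here: for star-shaped domains no such bound exists \cite{her}.

Embedding in a ball is a stronger requirement, since all $n$ coordinate planes must be
controlled at once. Many constructions for ellipsoids and polydiscs are given in
Schlenk's book \cite{sch}. McDuff and Schlenk \cite{ms} solved the problem for
ellipsoids in $\R^4$, and Buse and Hind \cite{bh} showed that sufficiently stretched
ellipsoids fill a ball in every dimension. Guth's theorem on polydiscs \cite{guth},
together with John's theorem, embeds every convex body in $B(C_nV(K))$, where $C_n$
depends on $n$. The next example shows that the dependence on $n$ cannot be removed by
linear maps, or by first enclosing $K$ in an ellipsoid.

\begin{example}
Let $K=\{x\in\R^{2n}:\sum|x_i|\le1\}$. Its volume is $4^n/(2n)!$, and so
$V(K)\le4/n$. If $M$ is symplectic, then
$$|Me_1|\,|Me_{n+1}|\ge\langle Me_1,JMe_{n+1}\rangle=1.$$
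Hence $MK\subset B(b)$ forces $b\ge\pi$. Also, the ellipsoid of least volume containing
$K$ is $B(\pi)$. Both methods miss the bound \eqref{eq:V} by a factor of order $n$.
\end{example}

Our main result, Theorem \ref{thm:main}, says that volume is the only obstruction, up to
a factor independent of the dimension. \emph{There is an absolute constant $C$ such that
every convex body $K\subset\R^{2n}$ satisfies
$$\varphi(K)\subset B\big(C\,V(K)\big)$$
for some Hamiltonian diffeomorphism $\varphi$.} No symmetry of $K$ is assumed. For
ellipsoids any $C>4$ works (Theorem \ref{thm:ell}), and no $C<2$ works in all dimensions.
We do not determine the best constant.

The theorem replaces the cylinder of \cite{amo} by a ball. It therefore applies to
all generalised capacities in the sense of \cite{chls}. For the higher Ekeland--Hofer
capacities $c_k$ with $k\ge n$, and for the least area of a disc bounded by a Lagrangian
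torus, it improves the bounds that follow from \cite{amo} by a factor of order $n$. The new
bounds have the optimal order. We also obtain a version for norms of the inequality
$d_1(A)|Mx|^2\le\langle x,Ax\rangle$ supplied by Williamson's theorem.

The proof uses convexity only through Pisier's regular $M$-ellipsoid, which controls the
covering numbers of $K$. The idea of putting an $M$-ellipsoid in Williamson's normal form
comes from \cite{amo}. When its symplectic eigenvalues are equal, we straighten $K$ by an
explicit nonlinear map built from approximations at all scales. In general we first
embed the projection of $K$ along the short axes in a ball, by induction on $n$. That ball
is then used to equalise the long axes. This last step adapts the punctured torus
construction of Guth \cite{guth}.

Section 2 fixes notation and records the known results that we need. Section 3 treats
ellipsoids. Sections 4 and 5 treat sets that are efficiently covered by an ellipsoid, first
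with equal and then with arbitrary symplectic eigenvalues. The main theorem and its
consequences are in Section 6. One four-dimensional construction is deferred to the
appendix.

\section{Preliminaries}

A convex body is a compact convex set with nonempty interior. Ellipsoids are centred at the
origin, and $|\cdot|$ is the Euclidean norm. The letter $C$ stands for an absolute constant
whose value may change from line to line.

Let $X$ and $Y$ be compact subsets of symplectic manifolds of the same dimension. We write
$X\emb Y$ if, for every open set $U\supset Y$, some open neighbourhood of $X$ embeds
symplectically in $U$. This relation is transitive. It is preserved by Cartesian products
and, in $\R^{2n}$, by dilating both sets by the same factor. A local diffeomorphism that is
injective on a compact set is injective near it. Thus $X\emb Y$ holds whenever a
symplectic immersion defined near $X$ maps $X$ injectively into $Y$.

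For an ellipsoid $E\subset\R^{2n}$ put $\Pi(E)=n!\,\vol E=V(E)^n$, so that
$\Pi(E(a))=a_1\cdots a_n$. If $w_1,\dots,w_s$ are positive and have sum at most $1$, then
\begin{equation}\label{eq:prod}
E(a^{(1)})\times\cdots\times E(a^{(s)})\subset E\big(a^{(1)}/w_1,\dots,a^{(s)}/w_s\big).
\end{equation}

Let $\T=\R/\Z$. We give $\T^n\times\R^n$ the form $\sum d\theta_j\wedge d\xi_j$, and
call the $\xi_j$ the \emph{actions}. Let
$$\Delta(a)=\Big\{\xi\in\R^n:\xi_j\ge0,\ \sum_j\xi_j/a_j\le1\Big\}.$$
The following lemma is standard; see \cite{tra} and \cite[Lemma 5.3.1]{sch}.

\begin{lem}\label{lem:toric}
We have $E(a)\emb[0,1]^n\times\Delta(a)$ and $\T^n\times\Delta(a)\emb E(a)$.
\end{lem}

\begin{proof}
Let $\eta>0$. Any disc centred at $0$ has an area and orientation preserving embedding
$z\mapsto(u,v)$ in $(0,1)\times(0,\infty)$ with $v\le\pi|z|^2+\eta$
\cite[Section 3.1]{sch}. The product of $n$ such maps gives the first relation. For the
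second, use $(\theta,\xi)\mapsto\sqrt{(\xi+\eta)/\pi}\,e^{-2\pi i\theta}$ in each factor.
\end{proof}

Let $N(X,Y)$ be the least number of translates of $Y$ that cover $X$. We say that a nonempty
compact set $X$ is \emph{$M$-regular} with respect to an ellipsoid $E$ if
$$N(X,tE)\le e^{M/t}\qquad\text{for all }t\ge1.$$
Such a set has the following properties.
\begin{itemize}
\item[(R1)] For $\lambda\ge1$, it is $(M/\lambda)$-regular with respect to $\lambda E$.
\item[(R2)] If $M\ge1$, it lies in one translate of $2ME$, because $e^{1/2}<2$.
\item[(R3)] If $E=E(a)$, its projection on any collection of the coordinate planes
$(q_j,p_j)$ is $M$-regular with respect to the ellipsoid formed from the corresponding $a_j$.
\end{itemize}

We need the following refinement of Milman's $M$-ellipsoid theorem.

\begin{thm}[Pisier {\cite[Corollary 7.16]{pis}}]\label{thm:pis}
There is an absolute constant $c\ge1$ with the following property. For every convex body
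$L=-L$ in $\R^m$ there is an ellipsoid $D$ such that $N(L,tD)$ and $N(D,tL)$ are at most
$e^{cm/t}$ for all $t\ge1$.
\end{thm}

\begin{cor}\label{cor:pis}
Every convex body $K\subset\R^{2n}$ is $n$-regular with respect to an ellipsoid $E$ with
$V(E)\le C\,V(K)$.
\end{cor}

\begin{proof}
The body $L=K-K$ contains a translate of $K$, and $\vol L\le4^{2n}\vol K$ by the
Rogers--Shephard inequality \cite{rs}. Take $D$ from Theorem \ref{thm:pis}. Then
$\vol D\le e^{2cn}\vol L$, and by (R1) we may take $E=2cD$.
\end{proof}

Two more facts are used in Section 4. The first is Kirszbraun's theorem: a Lipschitz map from
a subset of one Euclidean space to another extends to the whole space with the same Lipschitz
constant. The second is \cite[Lemma 2.2]{dg}. If $\zeta$ is uniformly distributed on the unit
sphere of $\R^m$, $P$ is an orthogonal projection of rank $k<m$, and $0<\beta<1$, then
\begin{equation}\label{eq:dg}
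\operatorname{Prob}\big(|P\zeta|^2\le\beta k/m\big)\le(e\beta)^{k/2}.
\end{equation}

\section{Ellipsoids}

The result of this section lets us aim, in all later constructions, at any ellipsoid of
small volume. Its proof wraps a cube injectively around a torus, a method used in
\cite{tra,sch,lms}. The point here is a choice of the wrapping matrix that loses only a
bounded factor in every dimension.

\begin{thm}\label{thm:ell}
For every real positive definite matrix $A$ of order $2n$,
$$E_A\emb B\big(4V(E_A)\big)=B\Big(\frac{4\pi}{(d_1(A)\cdots d_n(A))^{1/n}}\Big).$$
\end{thm}

\begin{proof}
By Williamson's theorem and a dilation, we may assume that $E_A=E(a)$ and $V(E(a))=1/2$.
Then $\sum\lceil\log_2a_j\rceil\le0$. After enlarging the $a_j$, it is enough to prove
$E(a)\emb B(2)$ when $a_j=2^{e_j}$ for integers $e_j$ with sum $0$.

Let $I_+=\{j:e_j>0\}$, $I_-=\{i:e_i<0\}$ and $S=\sum_{j\in I_+}e_j$. Partition the
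integers of $[0,S)$ in two ways: into intervals $[s_j,s_j+e_j)$ with $j\in I_+$, and into
intervals $[t_i+e_i,t_i)$ with $i\in I_-$. Define an $n\times n$ matrix $G$ by
\begin{align*}
(Gz)_j&=2^{-e_j}z_j&&(j\notin I_-),\\
(Gz)_i&=2^{-e_i}\Big(z_i+\sum_{j\in I_+,\ s_j<t_i}2^{s_j-t_i}z_j\Big)&&(i\in I_-).
\end{align*}
This matrix is invertible and has nonnegative entries. Since the $s_j$ are distinct
integers, the sum of its $k$th row is at most $2/a_k$ for every $k$.

We claim that
\begin{equation}\label{eq:lattice}
\|Gz\|_\infty\ge1\qquad\text{for all }z\in\Z^n\setminus\{0\}.
\end{equation}
Suppose that $z\in\Z^n$ and $\|Gz\|_\infty<1$. Then $|z_j|<2^{e_j}$ for $j\notin I_-$. If
$z_j=0$ for all $j\in I_+$, the definition of $G$ gives $z=0$. Otherwise put
$Z=\sum_{j\in I_+}2^{s_j}z_j$, and among the $j\in I_+$ with $z_j\ne0$ take the one with least
$s_j$. Its term in $Z$ is not divisible by $2^{s_j+e_j}$, while all the other terms are. So $Z$
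is an odd multiple of $2^\nu$ for some $0\le\nu<S$. Choose $i\in I_-$ with
$t_i+e_i\le\nu<t_i$. Modulo $1$, the number $2^{e_i}(Gz)_i$ equals $2^{-t_i}Z$, whose distance
from $\Z$ is at least $2^{\nu-t_i}\ge2^{e_i}$. Hence $|(Gz)_i|\ge1$, a contradiction.
This proves \eqref{eq:lattice}.

For $0<\lambda<1$ consider the symplectic immersion
$$(u,\xi)\mapsto\big(\lambda G^{-1}u \bmod\Z^n,\ \lambda^{-1}G^T\xi\big).$$
By \eqref{eq:lattice} it is injective on $[0,1]^n\times\Delta(a)$. The bound on the row sums
gives $G^T\Delta(a)\subset\Delta(2,\dots,2)$. Letting $\lambda\to1$, we obtain
$$[0,1]^n\times\Delta(a)\emb\T^n\times\Delta(2,\dots,2).$$
Lemma \ref{lem:toric} completes the proof.
\end{proof}

\begin{rem}
The factor $4$ cannot be replaced by a number less than $2$. The $n$th Ekeland--Hofer capacity
\cite{eh} equals $2$ on $E(1,\dots,1,2)$ and equals $b$ on $B(b)$, whereas
$V(E(1,\dots,1,2))=2^{1/n}$.
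\end{rem}

\section{Equal symplectic eigenvalues}

We next consider sets that are regular with respect to a ball. After a unitary change of
variables, a few of the coordinates $q_j$ determine a point of such a set approximately, and
more coordinates determine it more accurately. This is the usual random projection argument of
Johnson--Lindenstrauss type. We then subtract the resulting approximations by a symplectic map.
The large errors made in doing so fall on few coordinates, and so they cost little volume.

\begin{thm}\label{thm:round}
Let $M\ge n$, and let $X\subset\R^{2n}$ be $M$-regular with respect to $B(b)$. Then
$X\emb B\big(C(M/n)^2b\big)$.
\end{thm}

\begin{proof}
By (R1) and a dilation, we may assume that $X$ is $n$-regular with respect to the Euclidean
unit ball. We must show that $X\emb B(C)$.

\emph{Choice of coordinates.} For $0\le k\le n$ let $P_kx=(q_1,\dots,q_k)$, with $P_0=0$.
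For $k\ge1$, cover $X$ by at most $e^k$ balls of radius $n/k$, and let $Y_k$ be the set of their
centres. The group $U(n)$ of orthogonal symplectic matrices acts transitively on the unit
sphere. Apply a random element of this group, and use \eqref{eq:dg} with $\beta=e^{-7}$. For a
fixed pair $y,y'\in Y_k$, the inequality
$$|y-y'|\le47\sqrt{n/k}\;|P_k(y-y')|$$
fails with probability at most $e^{-3k}$. Since $\sum_{k\ge1}e^{2k}e^{-3k}<1$, we may assume
that it holds for all $k$ and all pairs. Replacing points of $X$ by nearby centres, we get
\begin{equation}\label{eq:proj}
|x-x'|\le100(n/k)^2\big(|P_k(x-x')|+1\big)\qquad(x,x'\in X).
\end{equation}

Put $k_i=\lfloor n/2^i\rfloor$ and $L_i=100\cdot4^{i+1}$, and let $m$ be the first index with
$k_m=0$. Then
\begin{equation}\label{eq:proj2}
|x-x'|\le L_i\big(|P_{k_i}(x-x')|+1\big)\qquad(x,x'\in X,\ 0\le i\le m).
\end{equation}
For $i<m$ this follows from \eqref{eq:proj}. For $i=m$ it follows from (R2), since the diameter
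of $X$ is at most $4n<4\cdot2^m$.

\emph{Approximations.} Choose a maximal subset of $X$ whose images under $P_{k_i}$ are at
mutual distance at least $1$. By \eqref{eq:proj2}, the inverse of $P_{k_i}$ on this subset is
$2L_i$-Lipschitz. Its Kirszbraun extension sends $P_{k_i}x$ to within $4L_i$ of $x$, for every
$x\in X$. Smoothing by convolution, we obtain smooth maps $\alpha_i,\beta_i:\R^n\to\R^n$ that
are $2L_i$-Lipschitz, depend only on $q_1,\dots,q_{k_i}$, and satisfy
\begin{equation}\label{eq:approx}
|q-\alpha_i(q)|\le5L_i,\qquad|p-\beta_i(q)|\le5L_i\qquad\text{for }(q,p)\in X.
\end{equation}
In particular $\alpha_m$ and $\beta_m$ are constant. For $0\le i<m$ and $y\in\R^n$, we write
$y^{(i)}$ for the block of coordinates $y_j$ with $k_{i+1}<j\le k_i$.

\emph{The first symplectic map.} Define
$$S(q)=\langle\beta_m,q\rangle+
\sum_{i=0}^{m-1}\big\langle\beta_i(q)-\beta_{i+1}(q),\,q-\alpha_i(q)\big\rangle.$$
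Then $\nabla S=\beta_0+\sum_{i<m}w_i$, where
$$w_i=(D\beta_i-D\beta_{i+1})^T(q-\alpha_i)-(D\alpha_i)^T(\beta_i-\beta_{i+1}).$$
Only the first $k_i$ coordinates of $w_i$ can be nonzero. At points of $X$, the Lipschitz bounds
and \eqref{eq:approx} give
$$|w_i|\le10L_i\cdot5L_i+2L_i\cdot25L_i=100L_i^2.$$
The map $(q,p)\mapsto(q,\tilde p)$ with $\tilde p=p-\nabla S(q)$ is symplectic. As
$w_h^{(i)}=0$ for $h>i$, on $X$ we have
\begin{equation}\label{eq:ptilde}
|\tilde p^{(i)}|\le5L_0+\sum_{h\le i}100L_h^2\le C\,16^i.
\end{equation}

\emph{The second symplectic map.} Define $\Psi:\R^n\to\R^n$ by
$$\Psi(q)^{(i)}=q^{(i)}-\alpha_{i+1}(q)^{(i)}.$$
Since $\alpha_{i+1}$ depends only on the blocks $q^{(h)}$ with $h>i$, the map $\Psi$ is a
diffeomorphism. So $(q,\tilde p)\mapsto(q',p')$, where $q'=\Psi(q)$ and
$D\Psi(q)^Tp'=\tilde p$, is a symplectic diffeomorphism. On $X$ we have
$|q'^{(i)}|\le5L_{i+1}$ by \eqref{eq:approx}. The $i$th block of the equation for $p'$ reads
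$$p'^{(i)}=\tilde p^{(i)}+\sum_{h<i}
\Big(\frac{\partial\alpha_{h+1}^{(h)}}{\partial q^{(i)}}\Big)^Tp'^{(h)}.$$
Together with \eqref{eq:ptilde} this gives
$$|p'^{(i)}|\le C\,16^i+\sum_{h<i}2L_{h+1}|p'^{(h)}|
\le C\,16^i\max\big(1,|p'^{(0)}|,\dots,|p'^{(i-1)}|\big).$$
By induction on $i$, we get $|p'^{(i)}|\le e^{C(i+1)^2}$.

\emph{The volume.} The image of $X$ thus lies in the product of the balls
$B^{2n_i}(e^{C(i+1)^2})$, $0\le i<m$, where $n_i=k_i-k_{i+1}\le n2^{-i}$. By \eqref{eq:prod}
with weights $2^{-i-1}$, this product lies in an ellipsoid $E$ with
$$\log\Pi(E)\le\sum_{i\ge0}n2^{-i}\big(C(i+1)^2+i+1\big)\le Cn.$$
So $V(E)\le C$, and Theorem \ref{thm:ell} gives $X\emb B(C)$.
\end{proof}

\section{Arbitrary symplectic eigenvalues}

The argument of Section 4 mixes the coordinate planes, and it loses too much volume when the
numbers $a_j$ are far apart. To equalise them we record a reduced copy of each plane in some
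auxiliary coordinates. The record locates the original point within a cell of known size. It
is then enough to map the original plane to a bounded region in a way that is injective on
each cell.

The next proposition provides such a map. It is a variant of the construction in \cite{guth},
with a bound that is linear in the auxiliary action $v$. This linearity lets us apply it in
many planes at once. The proof is in the appendix.

\begin{prop}\label{prop:fold}
Let $A\ge1$ and $R>0$. Give $Z=[-R,R]^2\times[0,1]\times[0,R]$ the coordinates $(x,y,u,v)$ and the
form $dx\wedge dy+du\wedge dv$. There is a symplectic immersion $F$ of a neighbourhood of $Z$ in
$\T^2\times\R^2$ with the following properties.
\begin{itemize}
\item[(i)] On $Z$ the actions of $F$ satisfy $0\le\xi_1\le6A+24v$ and $\xi_2=4v$.
\item[(ii)] If two points of $Z$ have the same image, and satisfy $|x-\tilde x|\le A$ and
$|y-\tilde y|<1$, then they are equal.
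\end{itemize}
\end{prop}

\begin{prop}\label{prop:help}
Let $M\ge r$, and let $X\subset\R^{2r}$ be $M$-regular with respect to $E(a_1,\dots,a_r)$. If
$0<b\le\min_ja_j$, then there is an ellipsoid $E'\subset\R^{8r}$ such that
$$X\times B^{6r}(b)\emb E'\qquad\text{and}\qquad\Pi(E')\le C^Ma_1\cdots a_r\,b^{3r}.$$
\end{prop}

\begin{proof}
After a dilation we may assume that $b=r$. By Lemma \ref{lem:toric} we may replace the ball
by the set $H$ of all $(u_{ij},v_{ij})$, $1\le i\le3$, $1\le j\le r$, with
$$0\le u_{ij}\le1,\qquad v_{ij}\ge0,\qquad\sum_{i,j}v_{ij}\le r.$$
Put $\varepsilon_j=(r/a_j)^{1/2}\le1$. We define a map on the four planes with index $j$, and omit
that index for the moment. First apply, in this order, the two linear symplectic maps
$$u_1'=u_1+\varepsilon q,\quad p'=p-\varepsilon v_1\qquad\text{and}\qquad
u_2'=u_2+\varepsilon p',\quad q'=q+\varepsilon v_2.$$
Coordinates that are not mentioned stay fixed. Next put $x=2q'/\varepsilon$ and
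$y=\varepsilon p'/2$. Finally apply Proposition \ref{prop:fold} to $(x,y,u_3,v_3)$, with
$A=2/\varepsilon^2$ and with $R$ large enough for all points of $X\times H$. The result is the
symplectic immersion
$$(q,p,u_1,v_1,u_2,v_2,u_3,v_3)\mapsto\big(F(x,y,u_3,v_3),\,u_1',v_1,u_2',v_2\big).$$

The product of these $r$ immersions is injective on $X\times H$. Indeed, suppose that two points
have the same $u_1',v_1,u_2',v_2$. Since $u_1,u_2\in[0,1]$, their values of $q$, of $q'$ and of $p'$
each differ by at most $1/\varepsilon$. So their values of $x$ differ by at most $A$, and their
values of $y$ by at most $1/2$. Now use (ii).

We estimate the image. By (i), and since $a_j\ge r$, the actions are nonnegative and
$$\sum_j\Big(\frac{\xi_{1j}}{a_j}+\frac{\xi_{2j}}{r}\Big)
\le\sum_j\Big(\frac{12}{r}+\frac{28v_{3j}}{r}\Big)\le40.$$
By Lemma \ref{lem:toric}, therefore,
\begin{equation}\label{eq:split}
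X\times H\emb E(40a_1,\dots,40a_r,40r,\dots,40r)\times X'.
\end{equation}
Here the ellipsoid lies in $\R^{4r}$, and $X'\subset\R^{4r}$ consists of the points
\begin{equation}\label{eq:Xprime}
(u_1',u_2';v_1,v_2)=(\varepsilon q,\varepsilon p;0,0)+(u_1,u_2;0,0)+(0,-\varepsilon^2v_1;v_1,v_2)
\end{equation}
that arise from $X\times H$. In this formula the entries are vectors in $\R^r$, and $\varepsilon$ is
the diagonal matrix with entries $\varepsilon_j$.

Let $t\ge1$. The map $(q,p)\mapsto(\varepsilon q,\varepsilon p)$ sends $E(a)$ to $B(r)$. So the first
term of \eqref{eq:Xprime} ranges over a set covered by $e^{M/t}$ balls of radius $t\sqrt{r/\pi}$.
The second term has norm at most $\sqrt{2r}$. For the third, round each coordinate of $(v_1,v_2)$
down to a multiple of $t^2$. The errors are at most $t^2$ each and have sum at most $r$, so the error
vector has norm at most $t\sqrt r$. This changes the third term by at most $t\sqrt{2r}$. With
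$k=\lfloor r/t^2\rfloor$, the number of rounded vectors is at most
$$\binom{2r+k}{k}\le\big(e(1+2t^2)\big)^{r/t^2}\le e^{3r/t}.$$
Altogether $X'$ is covered by at most $e^{4M/t}$ balls of radius $4t\sqrt r$. In other words, it is
$4M$-regular with respect to $B^{4r}(16\pi r)$. Theorem \ref{thm:round} gives
$X'\emb B^{4r}(C(M/r)^2r)$. Since $(M/r)^r\le e^M$, the proposition follows from
\eqref{eq:split} and \eqref{eq:prod}.
\end{proof}

We can now remove the auxiliary ball, by producing it from the set itself.

\begin{thm}\label{thm:reg}
There is an absolute constant $\Gamma$ such that $X\emb B(\Gamma\,V(E))$ whenever
$X\subset\R^{2n}$ is $n$-regular with respect to an ellipsoid $E$.
\end{thm}

\begin{proof}
We use induction on $n$, and fix $\Gamma\ge144$ at the end. The constants $C$ below do not depend
on $\Gamma$. For $n\le3$ the assertion follows from (R2) and Theorem \ref{thm:ell}.

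Let $n\ge4$. By Williamson's theorem we may assume that $E=E(a)$ with $a_1\le\cdots\le a_n$. Put
$$m=\lfloor n/4\rfloor\ge n/8,\qquad l=n-m\ge3m,\qquad g=(a_1\cdots a_l)^{1/l}.$$
Let $X_0$ be the projection of $X$ on the first $l$ planes. Since $n/\sqrt2\le l$, properties (R1)
and (R3) show that $X_0$ is $l$-regular with respect to $E(2a_1,\dots,2a_l)$. By the induction
hypothesis,
\begin{equation}\label{eq:X0}
X_0\emb B^{2l}(b),\qquad\text{where }b=\lambda^2g\text{ and }\lambda=\sqrt{2\Gamma}.
\end{equation}

Each index $j>l$ has $a_j\ge g$. Divide these indices into
$$J_1=\{j>l:a_j\le\lambda g\}\qquad\text{and}\qquad J_2=\{j>l:a_j>\lambda g\}.$$
Put $a_j'=\lambda g$ for $j\in J_1$, and $a_j'=\max(a_j,b)$ for $j\in J_2$. In both cases
\begin{equation}\label{eq:infl}
a_j\le a_j'\le\lambda a_j.
\end{equation}
For $s=1,2$, let $r_s$ be the size of $J_s$, and let $X_s$ be the projection of $X$ on the planes
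indexed by $J_s$. Factors of dimension zero are omitted in what follows. By (R3) and \eqref{eq:infl},
$X_s$ is $n$-regular with respect to the ellipsoid formed from the $a_j'$, $j\in J_s$.

For $s=1$ this ellipsoid is a ball. Theorem \ref{thm:round} and the inequality
$(n/r_1)^{r_1}\le e^n$ give an ellipsoid $E_1$ with
$$X_1\emb E_1,\qquad\Pi(E_1)\le C^n\prod_{j\in J_1}a_j'.$$
For $s=2$, Proposition \ref{prop:help} gives an ellipsoid $E_2$ with
$$X_2\times B^{6r_2}(b)\emb E_2,\qquad\Pi(E_2)\le C^nb^{3r_2}\prod_{j\in J_2}a_j'.$$
We have $X\subset X_0\times X_1\times X_2$, and
$B^{2l}(b)\subset B^{6r_2}(b)\times B^{2(l-3r_2)}(b)$. Hence \eqref{eq:X0} yields
$$X\emb E_1\times E_2\times B^{2(l-3r_2)}(b).$$
By \eqref{eq:prod} and \eqref{eq:infl}, this product lies in an ellipsoid $E'$ with
$$\Pi(E')\le C^nb^l\lambda^m\prod_{j>l}a_j=C^n(2\Gamma)^{n-m/2}\,\Pi(E)
\le C^n(2\Gamma)^{15n/16}\,\Pi(E).$$
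By Theorem \ref{thm:ell}, $X\emb B\big(C(2\Gamma)^{15/16}V(E)\big)$. This last constant $C$ depends
neither on $n$ nor on $\Gamma$. Choosing $\Gamma$ so large that $C(2\Gamma)^{15/16}\le\Gamma$
closes the induction.
\end{proof}

\section{The embedding theorem for convex bodies and other applications}

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. For every $n$ and every convex body
$K\subset\R^{2n}$, there is a compactly supported Hamiltonian diffeomorphism $\varphi$ of $\R^{2n}$
such that
$$\varphi(K)\subset\operatorname{int}B\big(C\,(n!\,\vol K)^{1/n}\big).$$
\end{thm}

\begin{proof}
By Corollary \ref{cor:pis} and Theorem \ref{thm:reg}, a neighbourhood of $K$ embeds symplectically
in the interior of such a ball. By the extension after restriction principle
(\cite{eh}, \cite[Appendix A]{sch}), a symplectic embedding of a neighbourhood of a convex body in
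$\R^{2n}$ agrees on that body with a compactly supported Hamiltonian diffeomorphism.
\end{proof}

Our first application treats all the dilates of $K$ at once. The gluing argument in its proof is of
the kind used by Pelayo and V\~u Ng\d{o}c \cite{pv}.

\begin{cor}\label{cor:norm}
Let $\|\cdot\|$ be a norm on $\R^{2n}$ with unit ball $K$, and let $\delta>0$. There is a symplectic
embedding $\psi:\R^{2n}\to\R^{2n}$ such that
$$\pi|\psi(x)|^2\le C\,V(K)\max(\|x\|^2,\delta)\qquad\text{for all }x.$$
\end{cor}

\begin{proof}
Conjugating by a dilation, we may assume that $\delta=1$. Take $\varphi$ from Theorem
\ref{thm:main}, with $\varphi(K)\subset\operatorname{int}B(b)$ and $b=CV(K)$. Put
$\varphi_s(x)=s\varphi(x/s)$. For $i\ge0$ and $2^i\le s\le2^{i+1}$, the set $\varphi_s(2^iK)$ lies in
the interior of $B(4^{i+1}b)$. Cutting off the Hamiltonian of the path $\varphi_s$, we get a
symplectic diffeomorphism $g_i$ supported in that ball, with
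$g_i\circ\varphi_{2^i}=\varphi_{2^{i+1}}$ on $2^iK$. Let
$$\psi_i=g_0^{-1}\circ\cdots\circ g_{i-1}^{-1}\circ\varphi_{2^i}.$$
Then $\psi_{i+1}=\psi_i$ on $2^iK$, and $\psi_i(2^iK)\subset B(4^ib)$. So $\psi=\lim\psi_i$ is a
symplectic embedding, and $\pi|\psi(x)|^2\le4b\max(\|x\|^2,1)$.
\end{proof}

For $\|x\|^2=\langle x,Ax\rangle$ the corollary reads
$$\big(d_1(A)\cdots d_n(A)\big)^{1/n}|\psi(x)|^2\le C\max\big(\langle x,Ax\rangle,\delta\big).$$
With linear maps $\psi$, such an inequality holds only with $d_1(A)$ in place of the geometric mean.

A \emph{generalised capacity} on $\R^{2n}$ is a function $c$ from subsets to $[0,\infty]$ that is
monotone under inclusion, invariant under compactly supported Hamiltonian diffeomorphisms, and
satisfies $c(\lambda X)=\lambda^2c(X)$ for $\lambda>0$; compare \cite{chls}. Nothing is assumed about
its value on the cylinder.

\begin{cor}
Let $K\subset\R^{2n}$ be a convex body.
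\begin{itemize}
\item[(i)] Every generalised capacity satisfies $c(K)\le C\,c(B(1))\,V(K)$.
\item[(ii)] The Ekeland--Hofer capacities satisfy $c_k(K)\le C\lceil k/n\rceil\,V(K)$ for all $k\ge1$.
\item[(iii)] Every Lagrangian torus in $K$ bounds a disc in $\R^{2n}$ whose symplectic area is
positive and at most $C(\vol K)^{1/n}$.
\end{itemize}
\end{cor}

\begin{proof}
Part (i) is immediate from Theorem \ref{thm:main}. Part (ii) follows because
$c_k(B(1))=\lceil k/n\rceil$ \cite{eh}. Cieliebak and Mohnke \cite{cm} proved that, for a Lagrangian
torus in the interior of $B(b)$, the infimum of the positive areas of discs with boundary on the torus
is at most $b/n$. Since $V(K)\le n(\vol K)^{1/n}$, this gives (iii).
\end{proof}

Balls show that (i) and (ii) are optimal up to the value of $C$, and the product of $n$ equal circles
in a polydisc shows the same for (iii). In particular, (ii) determines the suprema over convex bodies of
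the higher capacity ratios studied in \cite{bblm}, up to a factor independent of $k$ and $n$.

We finish with a packing statement.

\begin{cor}
Let $K_1,\dots,K_N$ be convex bodies and $B$ a ball in $\R^{2n}$. If
$\sum_i\vol K_i\le C^{-n}\vol B$, then the $K_i$ have pairwise disjoint symplectic images in $B$.
\end{cor}

\begin{proof}
Let $B$ have centre $0$ and radius $R$. For a suitable $C$, Theorem \ref{thm:main} embeds the bodies in
balls of radii $r_1\ge\cdots\ge r_N$, after reordering, with $\sum_i(2r_i)^{2n}<(R/2)^{2n}$. Comparing
volumes, we can successively choose points $x_i$ with $|x_i|\le R/2$ and $|x_i-x_h|>2r_h$ for all $h<i$.
The balls with centres $x_i$ and radii $r_i$ are disjoint and lie in $B$.
\end{proof}

\section*{Appendix: Proof of Proposition \ref{prop:fold}}

Following \cite{guth}, we pinch the square into a chain of strips joined by thin necks. All the strips
are wound around one annulus. The necks have to cross that annulus, and the coordinate $u$ is used to
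lift them over it.

\emph{A curve on the cylinder.} Picture $\T\times\R$ with $\theta$ horizontal and $\xi$ vertical.
Consider the simple closed polygon that rises along $\theta=0$ from $\xi=-1$ to $\xi=2A+1$, runs to
the right as far as $\theta=1/2$, descends to $\xi=-1$, and runs to the right as far as $\theta=1$.
Round it smoothly within distance $1/20$ of its corners. Let $\gamma:\R/T\Z\to\T\times\R$ be the
arc length parametrisation with $\gamma(0)=(0,0)$. Let $\nu$ be its left unit normal and $\kappa$
its curvature. We single out three open parameter intervals, on which $\kappa=0$:
\begin{itemize}
\item $I_0=(0,2A)$, where $\gamma(s)=(0,s)$;
\item $I_1$, which corresponds to the part $1/8<\theta<3/8$ of the top side;
\item $I_2$, which corresponds to the part $5/8<\theta<7/8$ of the bottom side.
\end{itemize}
On $I_1$ and $I_2$ the normal $\nu$ points upwards.

For small $\delta>0$, define an open subset of $(\R/T\Z)\times\R$, with coordinates $(s,t)$, by
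$$W=\{|t|<\delta\}\cup(I_0\times\R)\cup\big(I_1\times(0,\infty)\big)\cup\big(I_2\times(-\infty,0)\big).$$
On $W$ put
$$\iota(s,t)=\gamma(s)+r\,\nu(s),\qquad r=\frac{2t}{1+\sqrt{1-2\kappa(s)t}}.$$
Then $t=r-\kappa r^2/2$, and so
$\iota^*(d\theta\wedge d\xi)=(1-\kappa r)\,ds\wedge dr=ds\wedge dt$.

If $\delta$ is small, $\iota$ is injective on the strip $|t|<\delta$. It wraps $I_0\times\R$ around the
annulus $0<\xi<2A$ by $(s,t)\mapsto(-t,s)$. The only other points mapped into this annulus belong to
the strip and have $s$ on the descending side. The last two pieces of $W$ are mapped injectively, above
the top side and below the bottom side, and no other points are mapped into their images. Consequently,
if $\iota(s,t)=\iota(\tilde s,\tilde t)$, then one of the following holds:
\begin{itemize}
\item[(a)] $s=\tilde s$ in $\R/T\Z$, and $t-\tilde t\in\Z$;
\item[(b)] one of $s,\tilde s$ lies in $I_0$, and the other corresponds to the descending side.
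\end{itemize}

\emph{The immersion.} Choose a smooth $T$-periodic function $h$ that increases from $0$ to $2$ on $I_1$,
decreases from $2$ to $0$ on $I_2$, and is constant on the two remaining arcs. As these intervals have
length $1/4$, we can arrange that $|h'|\le12$. Thus $h=0$ on $I_0$, and $h=2$ on the descending side.
Choose also a smooth $T$-periodic function $\rho:\R\to(0,1]$ with
$$\rho<\delta/R\ \text{ outside }I_0+T\Z,\qquad\int_0^T\rho>A.$$
This is possible since $I_0$ has length $2A$. Given $(x,y,u,v)$, define $s\in\R$, $t$ and $u'$ by
$$x=\int_0^s\rho,\qquad t=\rho(s)y+v\,h'(s),\qquad u'=u-h(s).$$
A direct computation gives $ds\wedge dt+du'\wedge dv=dx\wedge dy+du\wedge dv$.

For points of $Z$ we have $(s\bmod T,t)\in W$. Indeed, there is no condition over $I_0$; we have
$t>-\delta$ over $I_1$ and $t<\delta$ over $I_2$; and $|t|<\delta$ elsewhere. Hence
$$(\theta_1,\xi_1)=\iota(s,t),\qquad(\theta_2,\xi_2)=(u'/4\bmod1,\ 4v)$$
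defines a symplectic immersion $F_0$ of a neighbourhood of $Z$. On $Z$ it satisfies
$$-2-12v\le\xi_1\le2A+2+12v.$$
Let $F$ be $F_0$ followed by the symplectic diffeomorphism
$$(\theta_1,\xi_1,\theta_2,\xi_2)\mapsto(\theta_1,\ \xi_1+3\xi_2+2,\ \theta_2-3\theta_1,\ \xi_2).$$
The first action of $F$ lies between $0$ and $2A+4+24v\le6A+24v$. This proves (i).

To prove (ii), take two points of $Z$ with the same image under $F_0$, and with $|x-\tilde x|\le A$ and
$|y-\tilde y|<1$. Then $v=\tilde v$ and $u'-\tilde u'\in4\Z$. In case (b) we would have
$1\le|u'-\tilde u'|\le3$, so case (a) holds. Thus $x-\tilde x$ is an integer multiple of
$\int_0^T\rho>A$, which forces $x=\tilde x$ and $s=\tilde s$. Now $t-\tilde t=\rho(s)(y-\tilde y)$ is an
integer of modulus less than $1$, so $y=\tilde y$. Finally $u-\tilde u\in4\Z$ gives $u=\tilde u$. \qed

\end{document}
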